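\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spc}{\operatorname{Spc}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

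\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Strict polynomial functors]{\bf Support varieties and tensor ideals for strict polynomial functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP_d$ be the category of strict polynomial functors of degree $d$ over a commutative Noetherian ring, or equivalently the category of modules for the Schur algebra $S(n,d)$ with $n\geq d$. We classify the thick and the localizing ideals of its derived category for the internal tensor product, and prove the telescope conjecture for tensor ideals. The Balmer spectrum is described by an explicit projective variety, whose points are the products of weighted homogeneous additive polynomials. The proof combines Steinberg's tensor product theorem, the stratification theorems of Quillen and of Benson, Iyengar and Krause, and a family of cohomology classes defined by partial diagonals. Over a field, we show that the dimension of the support variety of a functor is the rate of growth of its iterated Koszul duals. Formulas are given for the varieties of pointwise tensor products, Frobenius twists and projective functors.
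\end{abstract}

\maketitle

\section{Introduction}

\subsection{} A basic problem about a tensor triangulated category is to classify its tensor ideals. For the representations of a finite group, the thick ideals were classified by Benson, Carlson and Rickard \cite{BCR} and the localizing ideals by Benson, Iyengar and Krause \cite{BIK}. In both cases the answer is given by the cohomology ring. Krause \cite{Kr} observed that the category $\cP_d$ of strict polynomial functors of degree $d$ \cite{FS} has an internal tensor product, which lifts the tensor product of representations of the symmetric group $\Sigma_d$ \cite{AR}. To our knowledge, the classification problem for its derived category $\cT_d$ has remained open. Ordinary support varieties give no information here. The tensor unit is projective, and over a field the category $\cP_d$ has finite global dimension.

We solve this problem in every degree and over every commutative Noetherian ring. Over an algebraically closed field of characteristic $p$ the answer is as follows. Give the variable $x_n$ weight $n$, and call a nonzero polynomial
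\[ c_0x_1^{p^s}+c_1x_p^{p^{s-1}}+\dots+c_sx_{p^s} \]
an \emph{additive form}. The products of additive forms that have total weight $d$, taken up to scalars, make up a projective variety $X_d$. The multiplicative group $\mathbb{G}_m$ acts on it by $x_n\mapsto ux_n$. We prove that the Balmer spectrum of the compact objects of $\cT_d$ is the space of irreducible $\mathbb{G}_m$-stable closed subsets of $X_d$, and that localizing ideals correspond to arbitrary subsets of this space (Theorems~\ref{thm:localizing} and \ref{thm:thick}). The cohomological variety of $\Sigma_d$ appears as one affine chart of $X_d$, and the rest of $X_d$ records Frobenius twists.

The closest earlier work is that of Balmer and Gallauer \cite{BG} on complexes of all permutation modules for a finite group. It was extended to Noetherian coefficients by G\'omez \cite{Go}, Dubey and G\'omez \cite{DG}, and G\'omez and Miller \cite{GM}. Two of our tools, modular fixed points and cohomology twisted by a representation sphere, come from \cite{BG}; for the use of a single twist see also \cite{GM}. The category $\cT_d$ is a tensor subcategory of theirs, but it is not an ideal, and many of their primes become equal on it. For instance, the three classes of transitive $2$-subgroups of $\Sigma_4$ give three closed points in \cite{BG} and only one here. Our proof does not use their classification.

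\subsection{} Section 2 fixes notation and states the results on group cohomology that we need. In Section 3 we show that $\cT_d$ is generated by objects coming from products of symmetric groups. This uses Steinberg's theorem, together with the principle that Young permutation modules suffice as test objects, which underlies the support theories of Hemmer and Nakano \cite{HN} and of Nakano and Xiang \cite{NX}.

Section 4 contains the main computation. We attach to each partition of $d$ a class in $\Ext^\bullet(S^d,\Gamma^d)$, and show that the generating function of these classes factors into additive forms on every elementary abelian subgroup. Unique factorization then shows that the classes separate points. Descriptions of the cohomology of symmetric groups by divisors, in a similar spirit, go back to Strickland and Turner \cite{ST}.

In Section 5 we define supports, and prove the classification theorems and a finite generation theorem. The descent argument follows the pattern of \cite{BHSZ,Go}. The vanishing of a product of cones, from which we deduce finite generation, is the kind of relation studied by Elias and Hogancamp \cite{EH}. Krause asked for a description of the powers of the Koszul duality functor \cite[Section 1]{Kr}, and in Section 6 we determine their rate of growth on every object. Section 7 contains calculations of support varieties and ends with two questions.

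\section{Notation and Preliminaries}

\subsection{} Let $k$ be a commutative Noetherian ring and let $d\geq 1$. For a partition $\lambda\vdash d$ we write $\ell(\lambda)$ for the number of parts, $\Sigma_\lambda$ for a Young subgroup of type $\lambda$, and $M^\lambda=k[\Sigma_d/\Sigma_\lambda]$. The \emph{type} of a set partition is the list of the sizes of its blocks.

Our reference for $\cP_d$ is \cite{Kr}. The values of a functor are allowed to be arbitrary $k$-modules. We write $\otimes$ for the pointwise tensor product, and $\odot$ for the derived internal tensor product on the unbounded derived category $\cT_d:=\mathsf{D}(\cP_d)$. The unit is $\one=\Gamma^d$. The functors $\Gamma^\lambda=\Gamma^{\lambda_1}\otimes\Gamma^{\lambda_2}\otimes\cdots$ are projective generators, and $\Lambda^\lambda$ and $S^\lambda$ are defined in the same way.

\begin{theorem}[\cite{Ch,To,Kr}] \label{thm:koszul}
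The functor $\Theta:=\Lambda^d\odot-$ is an autoequivalence of $\cT_d$, and $\Lambda^d\odot\Lambda^d\cong S^d$. If $k$ is a field, then $\Theta^2$ is a Serre functor on the subcategory $\cT_d^c$ of compact objects.
\end{theorem}

Over a field, $\cT_d^c$ is the bounded derived category of the functors of finite length.

An \emph{ideal} always means a tensor ideal, and $\Loc(F)$ is the localizing ideal generated by $F$. A \emph{tensor functor} is an exact, symmetric monoidal, coproduct preserving functor between rigidly-compactly generated categories. A tensor functor $f^*$ has a right adjoint $f_*$, which preserves coproducts and satisfies the projection formula $f_*(f^*F\otimes J)\cong F\otimes f_*J$ \cite[Section 2]{BDS}.

\subsection{} \label{S:young} Let $\cY_d$ be the category of direct summands of finite sums of the modules $M^\lambda$. The Schur functor is a symmetric monoidal equivalence from the finitely generated projective objects of $\cP_d$ to $\cY_d$, and it sends $\Gamma^\lambda$ to $M^\lambda$ (cf.\ \cite{AR}). We may therefore view $\cP_d$ as the category of contravariant $k$-linear functors on $\cY_d$. The value of $F$ on $V^{\otimes d}$ is $F(V^*)$, and the Schur functor is evaluation on $k\Sigma_d$.

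Taking K-projective resolutions, we identify $\cT_d$ with the localizing subcategory generated by $\cY_d$ in the homotopy category of complexes of $k\Sigma_d$-modules. Then $\odot$ is the tensor product over $k$ with the diagonal action. The compact objects are the bounded complexes over $\cY_d$, and they are dualizable. For a product $W$ of symmetric groups we have in the same way categories $\cY_W$, $\cP_W$ and $\cT_W$, where $\cP_W$ consists of strict polynomial functors in several variables.

The next lemma is the dominance order argument of \cite{HN} and \cite[Theorem 5.2.1]{NX}.

\begin{lemma} \label{lem:young}
Let $K$ be a field and let $W$ be a product of symmetric groups. Then $\cY_W$ generates $\mathsf{D}^b(\operatorname{mod}KW)$ as a thick subcategory.
\end{lemma}

\begin{proof}
The simple $KW$-modules are outer tensor products, so we may assume that $W$ has one factor. The module $M^\lambda$ has a filtration by the Specht module of shape $\lambda$, taken once, and Specht modules of shapes $\mu\rhd\lambda$. By induction, all Specht modules lie in the thick subcategory. Each simple module $D^\lambda$ occurs once in the Specht module of shape $\lambda$, and the other composition factors are of the form $D^\mu$ with $\mu\rhd\lambda$. A second induction gives all simple modules.
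\end{proof}

\subsection{} \label{S:groups} Let $K$ be a field of characteristic exponent $p$, so that $p=1$ in characteristic zero, and let $W$ be a finite group. Let $\cI(W)$ be the homotopy category of complexes of injective $KW$-modules, and let $\mathbf{i}D$ denote an injective resolution of a module $D$. The category $\cI(W)$ is rigidly-compactly generated, with unit $\mathbf{i}K$ and with compact objects $\mathsf{D}^b(\operatorname{mod}KW)$ \cite{BK}. Put $H_W:=\HH^{\mathrm{ev}}(W,K)$.

\begin{theorem}[\cite{BIK}] \label{thm:bik}
There are nonzero objects $J_\fq\in\cI(W)$, indexed by the homogeneous primes $\fq$ of $H_W$, with the following properties.
\begin{itemize}
\item[(a)] The objects $J_\fq$ generate $\cI(W)$ as a localizing ideal.
\item[(b)] If $J\otimes J_\fq\neq 0$, then $J_\fq\in\Loc(J)$.
\item[(c)] For homogeneous $c\in H_W$, one has $\operatorname{cone}(c)\otimes J_\fq\neq0$ if and only if $c\in\fq$.
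\end{itemize}
\end{theorem}

Here $J_\fq$ is the local cohomology of $\mathbf{i}K$ at $\fq$.

For an elementary abelian $p$-subgroup $E\leq W$ (trivial if $p=1$), set $\widehat{E}:=\Hom(E,\C^\times)$ and write this group additively. The first Chern class embeds $\widehat{E}$ in $\HH^2(E,K)$, and we identify a character with its Chern class. Let $\Omega$ be an algebraically closed extension of $K$. Every additive map $v:\widehat{E}\to\Omega$ extends uniquely to a $K$-algebra map $H_E\to\Omega$. By composing with restriction, the pair $(E,v)$ defines an $\Omega$-point of $\Spec H_W$. Conjugate pairs define the same point.

\begin{theorem}[\cite{Qu}] \label{thm:quillen}
Every $\Omega$-point of $\Spec H_W$ is defined by a pair $(E,v)$.
\end{theorem}

One can take $v$ to be injective, by replacing $E$ with the annihilator of $\ker v$.

\section{Fixed Points and Frobenius Twists}

\subsection{} \label{S:brauer} In this subsection we work over a field $K$ of characteristic exponent $p$. Call $\rho\vdash d$ \emph{$p$-adic} if each of its parts is a power of $p$. Let $r_i$ be the number of parts equal to $p^i$, where only $i=0$ is used if $p=1$. Fix a set partition $B_\rho$ of $\{1,\dots,d\}$ of type $\rho$, with Young subgroup $\Sigma_\rho$. Let
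\[ W_\rho:=N_{\Sigma_d}(\Sigma_\rho)/\Sigma_\rho\cong\Sigma_{r_0}\times\Sigma_{r_1}\times\cdots. \]
This is the group of permutations of the set $B_\rho$ that preserve the sizes of the blocks.

Let $X$ be a finite $\Sigma_d$-set whose stabilizers are Young subgroups, and let $X^\rho$ be the $W_\rho$-set of fixed points of $\Sigma_\rho$. A Sylow $p$-subgroup $P$ of $\Sigma_\rho$ is transitive on each block of $B_\rho$, so $X^\rho=X^P$. A homomorphism $KX\to KX'$ is an invariant matrix indexed by $X'\times X$, and we send it to the submatrix indexed by $X'^\rho\times X^\rho$. This respects composition, because each nontrivial orbit of $P$ has size divisible by $p$. It also respects tensor products. Extending this form of the Brauer construction to summands, sums and complexes, we obtain
\[ \Br_\rho:\cY_d\to\cY_{W_\rho}\quad\text{and a tensor functor}\quad \Br_\rho:\cT_d\to\cT_{W_\rho}. \]

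For $N\in\cP_{W_\rho}$ put $N^\rho:=N\circ\Br_\rho\in\cP_d$. The functor $N\mapsto N^\rho$ is exact. For a matrix $g$, let $g^{(i)}$ be obtained by raising each entry to the power $p^i$. Then $\Br_\rho(g^{\otimes d})=\bigotimes_i(g^{(i)})^{\otimes r_i}$, and the same holds after any extension of scalars. Hence $N^\rho(V)=N(V,V^{(1)},V^{(2)},\dots)$. In particular,
\begin{equation} \label{eq:twist}
(N_0\boxtimes N_1\boxtimes N_2\boxtimes\cdots)^\rho\cong N_0\otimes N_1^{(1)}\otimes N_2^{(2)}\otimes\cdots.
\end{equation}

\subsection{} We return to the ring $k$. A \emph{stratum} is a pair $(\fp,\rho)$, where $\fp\in\Spec k$ and $\rho\vdash d$ is $p$-adic for the characteristic exponent $p$ of the residue field $K=k(\fp)$. Each stratum gives a tensor functor
\[ f^*=f^*_{\fp,\rho}:\cT_d\to\cI(W_\rho),\qquad F\mapsto\Br_\rho(K\otimes_kF)\otimes_K\mathbf{i}K. \]

\begin{theorem} \label{thm:generation}
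The functors $f^*$ and their right adjoints $f_*$ have the following properties.
\begin{itemize}
\item[(a)] For each stratum, $f^*(\cT_d^c)$ generates $\cI(W_\rho)$ as a localizing subcategory. In particular, $f_*J=0$ implies $J=0$.
\item[(b)] The images of the functors $f_*$, taken over all strata, generate $\cT_d$ as a localizing subcategory.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The module $\Br_\rho((K^d)^{\otimes d})=(K^d)^{\otimes B_\rho}$ contains every Young permutation module of $W_\rho$ as a summand. Apply Lemma~\ref{lem:young}. The second assertion follows by adjunction.

(b) Let $\cC$ be the localizing subcategory generated by the images. Suppose first that $k=K$ is a field. We claim that $N^\rho\in\cC$ for every $p$-adic $\rho$ and every $N\in\cP_{W_\rho}$ of finite length. The case $\rho=(1^d)$ gives $\cC=\cT_d$. We prove the claim by induction on $\ell(\rho)$, and write $W=W_\rho$.

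Assume to begin with that $N(KW)=0$. By exactness we may suppose that $N=N_0\boxtimes N_1\boxtimes\cdots$ is simple. Some $N_i$ is then killed by the Schur functor, so $p>1$ and the highest weight of $N_i$ is not $p$-restricted \cite[Section 6.4]{Gr}. By Steinberg's tensor product theorem \cite[II.3.17]{Ja}, we have $N_i\cong N'\otimes N''^{(1)}$ with $N''$ of degree $e>0$. Let $\sigma$ be obtained from $\rho$ by replacing $pe$ parts equal to $p^i$ with $e$ parts equal to $p^{i+1}$. By \eqref{eq:twist},
\[ N^\rho\cong\bigl(\cdots\boxtimes N_{i-1}\boxtimes N'\boxtimes(N''\otimes N_{i+1})\boxtimes N_{i+2}\boxtimes\cdots\bigr)^\sigma. \]
Since $\ell(\sigma)<\ell(\rho)$, this lies in $\cC$.

Now let $N$ be any object of finite length. Put $D=N(KW)$, and let $R^n\in\cP_W$ be the functor $\Ext^n_{KW}(-,D)$ on $\cY_W$. By adjunction, $\HH^n(f_*\mathbf{i}D)\cong(R^n)^\rho$. These objects vanish for $n<0$. For $n>0$ they lie in $\cC$, because $R^n(KW)=0$. The truncation $\tau_{\geq1}f_*\mathbf{i}D$ is the homotopy colimit of its bounded truncations, so it lies in $\cC$. As $f_*\mathbf{i}D\in\cC$, we get $(R^0)^\rho\in\cC$. The kernel and cokernel of the natural map $N\to R^0$ vanish on $KW$. Therefore $N^\rho\in\cC$, and the claim is proved.

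For general $k$, the functor $f^*_{\fp,\rho}$ factors through extension of scalars to $k(\fp)$, whose right adjoint is restriction of scalars. The case of a field shows that $k(\fp)\otimes_kF\in\cC$ for all $F$ and $\fp$. The residue fields generate $\mathsf{D}(k)$ as a localizing subcategory \cite{Ne1}, so $F\in\cC$.
\end{proof}

\section{Diagonal Classes and Additive Forms}

\subsection{\bf Diagonal classes} \label{S:diagonal} Let $\Sph^1=\Delta^1/\partial\Delta^1$ be the simplicial circle and let $\Sph=\Sph^1\wedge\Sph^1$. For a nonempty finite set $B$, let $C(B)$ be the reduced normalized chain complex of $\Sph^{\wedge B}$ with integer coefficients. The realization of $\Sph^{\wedge B}$ is the one point compactification of $\C^B$. Thus $C(B)$ has a fundamental cycle $z_B$ in its top degree $2|B|$, and $z_B$ is fixed by all permutations of $B$.

A simplex of $\Sph^{\wedge d}$ other than the base point is a $d$-tuple of simplices of $\Sph$, so its stabilizer is a Young subgroup. Hence
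\[ \cL=\cL_d:=k\otimes C(\{1,\dots,d\}) \]
is an object of $\cT_d^c$. We write $\cL^m$ for its powers with respect to $\odot$.

\begin{lemma} \label{lem:sphere}
The object $\cL$ has the following properties.
\begin{itemize}
\item[(a)] It is invertible, with inverse $S^d[-2d]$.
\item[(b)] The symmetry of $\cL\odot\cL$ is the identity.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The nondegenerate $n$-simplices of $(\Sph^1)^{\wedge d}$, apart from the base point, are the ordered set partitions of $\{1,\dots,d\}$ into $n$ blocks. The inner face maps merge adjacent blocks, and the outer faces are the base point. The dual of the reduced normalized chain complex is therefore the cobar complex
\[ \Gamma^d\to\bigoplus_{0<a<d}\Gamma^a\otimes\Gamma^{d-a}\to\dots\to(\Gamma^1)^{\otimes d}, \]
placed in degrees $1,\dots,d$. Since symmetric algebras are Koszul, it is quasi-isomorphic to $\Lambda^d[-d]$ (cf.\ \cite{Tot}). The Eilenberg--Zilber equivalence is natural, and hence equivariant. So the dual of $\cL$ is $\Lambda^d\odot\Lambda^d[-2d]$, and Theorem~\ref{thm:koszul} applies.

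(b) By (a), the symmetry is multiplication by an element of $k$. This element can be computed after forgetting the group action, and then $\cL\simeq k[2d]$.
\end{proof}

A set partition $\pi$ of $\{1,\dots,d\}$ gives a diagonal embedding $\Sph^{\wedge\pi}\subseteq\Sph^{\wedge d}$, so we may regard $z_\pi$ as a cycle in $\cL$.

\begin{defn}
For $\lambda\vdash d$, the \emph{diagonal class} $\alpha_\lambda:\one[2\ell(\lambda)]\to\cL$ is the morphism given by the invariant cycle $\sum_\pi z_\pi$, where $\pi$ runs over the set partitions of type $\lambda$.
\end{defn}

Equivalently, $\alpha_\lambda\in\Ext^{2(d-\ell(\lambda))}(S^d,\Gamma^d)$. By Lemma~\ref{lem:sphere}(b), the tensor product makes $\bigoplus_{m\geq0,\,j}\Hom(\one[2j],\cL^m)$ a commutative bigraded ring. Let
\[ A=A_d:=k[a_\lambda:\lambda\vdash d] \]
be the polynomial ring in which $a_\lambda$ has bidegree $(1,\ell(\lambda))$. Under $a_\lambda\mapsto\alpha_\lambda$, an element $a\in A$ of bidegree $(m,j)$ gives a morphism $\one[2j]\to\cL^m$. We denote its cone by $\Kos(a)$.

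\subsection{\bf Restriction to elementary abelian subgroups} \label{S:restriction} Fix a stratum $(\fp,\rho)$, and write $K=k(\fp)$, $B=B_\rho$, $W=W_\rho$ and $r=\ell(\rho)$. The fixed points of $\Sigma_\rho$ on $\Sph^{\wedge d}$ form $\Sph^{\wedge B}$. Thus $\Br_\rho(K\otimes\cL)=K\otimes C(B)$, and $z_B$ identifies $f^*\cL$ with $\mathbf{i}K[2r]$. In this way $f^*\alpha_\lambda$ becomes a class
\[ c_\lambda\in\HH^{2(r-\ell(\lambda))}(W,K). \]

Each simplex occurring in $z_\pi$ is nondegenerate of dimension $2|\pi|$, so it lies in no smaller diagonal. It follows that the part of $z_\pi$ supported on $\Sph^{\wedge B}$ is $z_\pi$ if $\pi$ is coarser than $B$, and is zero otherwise. Hence $c_\lambda$ is represented by the sum of the $z_\pi$ over the coarsenings $\pi$ of $B$ of type $\lambda$. In particular, $c_\rho=1$.

Let $x_1,x_2,\dots$ be variables and put $x_\lambda=x_{\lambda_1}x_{\lambda_2}\cdots$. Let $E\leq W$ be an elementary abelian $p$-subgroup. For an orbit $O$ of $E$ on $B$, let $n_O$ be the common size of the blocks in $O$. Let $U_O\leq\widehat{E}$ be the group of characters that are trivial on the stabilizer of a block in $O$. Then $|U_O|=|O|$, and $\C^O$ is the sum of the characters in $U_O$.

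The following is the Stong--Tamagawa formula for the Dickson invariants (cf.\ \cite[Section 8.1]{Sm}).

\begin{lemma} \label{lem:dickson}
Let $U$ be a finite-dimensional vector space over $\mathbb{F}_p$. In $\operatorname{Sym}(U)[T]$ one has
\[ \prod_{\chi\in U}(T+\chi)=\sum_{U'\leq U}\Bigl(\prod_{\chi\in U\setminus U'}\chi\Bigr)T^{|U'|}. \]
\end{lemma}

\begin{proof}
Let $n=\dim U$. The left side is additive in $T$, so it involves only the powers $T^{p^j}$. Both sides are monic. By Dickson's theorem, the invariants of $GL(U)$ form a polynomial ring on generators of degrees $p^n-p^j$, where $0\leq j<n$. Any two of these degrees add up to at least $p^n$, so the invariants of degree $p^n-p^j$ form a line. The coefficients of $T^{p^j}$ on the two sides lie on this line. Modulo a fixed subspace $U'$ of dimension $j$, both become the nonzero element $\prod_{\chi\notin U'}\chi$. They are therefore equal.
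\end{proof}

\begin{prop} \label{prop:factor}
For each orbit $O$, write $\prod_{\chi\in U_O}(T+\chi)=\sum_jb_{O,j}T^{p^j}$ in $H_E[T]$. Then
\[ \sum_{\lambda\vdash d}\res^W_E(c_\lambda)\,x_\lambda=\prod_Oh_O,\qquad\text{where}\quad h_O:=\sum_jb_{O,j}\,\bigl(x_{n_O|O|/p^j}\bigr)^{p^j}. \]
For an orbit of size one, $h_O=x_{n_O}$.
\end{prop}

\begin{proof}
View the coarsenings of $B$ as set partitions $\pi$ of the set $B$, and group them into $E$-orbits. An orbit with more than one element contributes a transfer from a proper subgroup $E'$ of $E$. Such a transfer is zero, because restriction from $E$ to $E'$ is surjective and $p$ divides $|E:E'|$.

Suppose that $\pi$ is fixed by $E$. The map defined by $z_\pi$ is the quasi-isomorphism $K[2|\pi|]\to K\otimes C(\pi)$, followed by the chain map of the inclusion of representation spheres that comes from $\C^\pi\subseteq\C^B$. This inclusion pulls the Thom class of $\C^B$ back to the Thom class of $\C^\pi$ times the Euler class of $\C^B/\C^\pi$. So $\pi$ contributes that Euler class, which is the product of the characters of $\C^B/\C^\pi$.

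If a part of $\pi$ meets two orbits of $E$, then $\C^\pi$ does not contain all the fixed vectors of $\C^B$. The trivial character then occurs in the quotient, and the contribution is zero. Otherwise $\pi$ is the union of an invariant partition of each orbit $O$. The invariant partitions of $O$ are coset partitions. They correspond to the subgroups $U'\leq U_O$, where $U'$ is the set of characters occurring in the functions that are constant on the parts. The partition attached to $U'$ has $|U'|$ parts, and each covers $n_O|O|/|U'|$ elements of $\{1,\dots,d\}$. The left side of the formula is thus
\[ \prod_O\ \sum_{U'\leq U_O}\Bigl(\prod_{\chi\in U_O\setminus U'}\chi\Bigr)\bigl(x_{n_O|O|/|U'|}\bigr)^{|U'|}. \]
Now apply Lemma~\ref{lem:dickson}.
\end{proof}

\subsection{\bf The variety $X_d$} Form the projective space $\Proj A$ with respect to the first grading. We regard its points with values in a field $\Omega$ over $k$ as nonzero polynomials $\sum_\lambda u_\lambda x_\lambda$, taken up to scalars. Let $p$ be the characteristic exponent of $\Omega$ and let $q$ be a power of $p$. An \emph{additive form of weight $q$} is a nonzero polynomial $\sum_{n\mid q}u_nx_n^{q/n}$ over $\Omega$. In characteristic zero it is a multiple of $x_1$.

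For a prime $p$, the additive forms of weight $p^s$ are parametrized by $\mathbb{P}^s$ over $k/pk$. If $d=p^{s_1}+\dots+p^{s_m}$, then multiplication of forms is a morphism
\begin{equation} \label{eq:mult}
(\mathbb{P}^{s_1}\times\dots\times\mathbb{P}^{s_m})_{k/pk}\to\Proj A.
\end{equation}

\begin{defn}
Let $X_d\subseteq\Proj A$ be the union of the section $x_1^d$ and the images of the morphisms \eqref{eq:mult} for all primes $p\leq d$. Let $Z_d\subseteq X_d$ be the subspace of bihomogeneous primes.
\end{defn}

The set $X_d$ is closed, and its points over an algebraically closed field are exactly the products of additive forms of total weight $d$. The closed subsets of $Z_d$ are cut out by bihomogeneous ideals. The minimal primes of such an ideal are bihomogeneous, so $Z_d$ is a Noetherian space in which every irreducible closed subset has a unique generic point. The second grading of $A$ corresponds to the action $x_n\mapsto ux_n$ of $\mathbb{G}_m$. Thus $Z_d$ is the space of irreducible $\mathbb{G}_m$-stable closed subsets of $X_d$.

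For each stratum, define
\[ \varphi_{\fp,\rho}:A\to H_{W_\rho}[t],\qquad a_\lambda\mapsto c_\lambda t. \]
This map is bigraded if $t$ has bidegree $(1,\ell(\rho))$ and $\HH^{2i}$ has bidegree $(0,-i)$. Since $c_\rho=1$, it defines a morphism $\theta_{\fp,\rho}:\Spec H_{W_\rho}\to\Proj A$, with $\theta_{\fp,\rho}(\fq)=\varphi_{\fp,\rho}^{-1}(\fq[t])$.

\begin{theorem} \label{thm:points}
The morphisms $\theta_{\fp,\rho}$ induce bijections
\begin{itemize}
\item[(a)] from $\coprod_{(\fp,\rho)}\Spec H_{W_\rho}$ to $X_d$;
\item[(b)] from the set of homogeneous primes in $\coprod_{(\fp,\rho)}\Spec H_{W_\rho}$ to $Z_d$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Fix $\fp$ and an algebraically closed extension $\Omega$ of $k(\fp)$. It suffices to prove that we get a bijection on $\Omega$-points for all such choices. By Proposition~\ref{prop:factor}, the point defined by $(E,v)$ is sent to the product of the additive forms $v(h_O)$. By Theorem~\ref{thm:quillen}, the image is contained in $X_d$. If $p=1$, both sides have one point, so assume that $p>1$.

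For surjectivity, take a product of additive forms. Consider one factor, of weight $q$, and let $n$ be the least index of a variable that occurs in it. After scaling, the factor is $\sum_jb_j(x_{q/p^j})^{p^j}$, where $b(T)=\sum_jb_jT^{p^j}$ is monic of degree $q/n=p^s$. The roots of $b$ form an additive subgroup of $\Omega$, and they all have the same multiplicity. Hence $b(T)=\prod_{\chi\in\mathbb{F}_p^s}(T+v(\chi))$, where $v$ is any homomorphism of $\mathbb{F}_p^s$ onto the group of roots. Assign to this factor $p^s$ blocks of size $n$, permuted regularly by the dual group of $\mathbb{F}_p^s$. Taking all the factors together gives a $p$-adic partition $\rho$ and a pair $(E,v)$ with $E\leq W_\rho$, whose image is the given product.

For injectivity, let $(E,v)$ and $(E',v')$ be pairs for $\rho$ and $\rho'$ with the same image. We may assume that $v$ and $v'$ are injective. Then
\[ v(b_{O,0})=\prod_{0\neq\chi\in U_O}v(\chi)\neq0. \]
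So $v(h_O)$ is a nonzero multiple of the variable $x_{n_O|O|}$ plus a polynomial in other variables, and it is therefore irreducible. Its variable of least index is $x_{n_O}$, which occurs with coefficient $1$. Thus $v(h_O)$, known up to a scalar, determines the integer $n_O$ and the group of roots $v(U_O)\leq\Omega$. By unique factorization, there is a bijection $O\mapsto O'$ between the orbits of $E$ and those of $E'$ such that
\[ n_O=n_{O'}\quad\text{and}\quad v(U_O)=v'(U_{O'}). \]
In particular $|O|=|O'|$ for all $O$, so $\rho=\rho'$.

The group $E$ acts faithfully on $B_\rho$, so the $U_O$ span $\widehat{E}$, and likewise for $E'$. Hence $v$ and $v'$ have the same image. Let $\iota:E\to E'$ be the isomorphism dual to $v^{-1}v'$. It carries the stabilizer of a block in $O$ to the stabilizer of a block in $O'$. There are therefore bijections $O\to O'$ that are equivariant along $\iota$. Since $n_O=n_{O'}$, they combine to an element of $W_\rho$. This element conjugates $(E,v)$ to $(E',v')$, so the two points are equal.

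(b) Homogeneous primes are sent to bihomogeneous primes. Conversely, suppose that $\theta_{\fp,\rho}(\fq)$ is bihomogeneous. Let $\fq'$ be the prime generated by the homogeneous elements of $\fq$. The images of $\fq$ and $\fq'$ contain the same bihomogeneous elements, so they coincide. By (a), $\fq=\fq'$.
\end{proof}

\section{Cohomology and Support Varieties}

\subsection{\bf Localizing ideals} Let $z\in Z_d$. By Theorem~\ref{thm:points}, we have $z=\theta_{\fp,\rho}(\fq)$ for a unique stratum and a unique homogeneous prime $\fq$. Put $\kappa(z):=f_*J_\fq$, where $f^*=f^*_{\fp,\rho}$.

\begin{defn}
The \emph{support} of $F\in\cT_d$ is $\supp(F):=\{z\in Z_d:F\odot\kappa(z)\neq0\}$.
\end{defn}

Every object of $\Loc(F)$ has support contained in $\supp(F)$. By the projection formula and Theorem~\ref{thm:generation}(a),
\begin{equation} \label{eq:test}
z\in\supp(F)\iff f^*F\otimes J_\fq\neq0.
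\end{equation}

\begin{prop} \label{prop:support}
Let $F,F'\in\cT_d$ and $z\in Z_d$.
\begin{itemize}
\item[(a)] $\Loc(F)=\Loc(\kappa(z'):z'\in\supp(F))$. In particular, $F=0$ if $\supp(F)$ is empty.
\item[(b)] For bihomogeneous $a\in A$, one has $z\in\supp(\Kos(a))$ if and only if $a\in z$.
\item[(c)] $\supp(\kappa(z))=\{z\}$.
\item[(d)] $\supp(F\odot F')=\supp(F)\cap\supp(F')$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $J\in\cI(W_\rho)$. By Theorem~\ref{thm:generation}(a), the ideal $\Loc(J)$ is generated as a localizing subcategory by the objects $f^*G\otimes J$ with $G$ compact. The projection formula then gives
\[ f_*(\Loc(J))\subseteq\Loc(f_*J), \]
and the same holds for a set of objects $J$. Theorems~\ref{thm:bik}(a) and \ref{thm:generation}(b) now show that the $\kappa(z')$ generate $\cT_d$ as a localizing ideal. So $F$ lies in the localizing ideal generated by the objects $F\odot\kappa(z')$, and this gives one inclusion. For the other, let $z\in\supp(F)$. By \eqref{eq:test} and Theorem~\ref{thm:bik}(b), we have $J_\fq\in\Loc(f^*F)$. Hence
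\[ \kappa(z)\in\Loc(f_*f^*F)=\Loc(F\odot f_*\mathbf{i}K)\subseteq\Loc(F). \]

(b) Write $\varphi_{\fp,\rho}(a)=ct^m$. Then $f^*\Kos(a)$ is a shift of $\operatorname{cone}(c)$, and $a\in z$ if and only if $c\in\fq$. Apply \eqref{eq:test} and Theorem~\ref{thm:bik}(c).

(c) We show that $\kappa(z)\odot\kappa(z')=0$ for $z\neq z'$. By symmetry, we may assume that some bihomogeneous $a$ lies in $z$ but not in $z'$. By (a) and (b), $\kappa(z)\in\Loc(\Kos(a))$ and $\Kos(a)\odot\kappa(z')=0$, which gives the vanishing. Finally, $\kappa(z)\neq0$ by Theorem~\ref{thm:generation}(a), so its support is nonempty.

(d) The left side is clearly contained in the right side. Let $z$ lie in both supports. By (a), the object $\kappa(z)\odot F'$ lies in $\Loc(F\odot F')$. It is nonzero, so its support is $\{z\}$ by (a) and (c). Hence $z\in\supp(F\odot F')$.
\end{proof}

\begin{theorem} \label{thm:localizing}
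The assignment $Y\mapsto\{F\in\cT_d:\supp(F)\subseteq Y\}$ is a bijection from the subsets of $Z_d$ to the localizing ideals of $\cT_d$.
\end{theorem}

\begin{proof}
The map is injective by Proposition~\ref{prop:support}(c). By Proposition~\ref{prop:support}(a), a localizing ideal is the image of the union of the supports of its objects.
\end{proof}

\subsection{\bf Finite generation} For $F,F'\in\cT_d^c$, set
\[ \cE(F,F'):=\bigoplus_{m\geq0}\ \bigoplus_{i\in\mathbb{Z}}\Hom(F[i],F'\odot\cL^m). \]
This is a module over $A$, and we grade it by $m$. Each graded piece is a finitely generated $k$-module. Let $a\in A$ be bihomogeneous with first degree $e$. The triangle that defines $\Kos(a)$ gives, up to shifts of the grading, an exact sequence of $A$-modules
\begin{equation} \label{eq:koszul}
0\to\bigl(\cE(F,F')/a\,\cE(F,F')\bigr)_{\geq e}\to\cE(F,F'\odot\Kos(a))\to\{\xi\in\cE(F,F'):a\xi=0\}\to0.
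\end{equation}
Fix an object $G$ that generates $\cT_d^c$ as a thick subcategory, for example $G=(k^n)^{\otimes d}$ with $n\geq d$.

\begin{theorem} \label{thm:fg}
Let $F,F'\in\cT_d^c$.
\begin{itemize}
\item[(a)] $\cE(F,F')$ is a finitely generated $A$-module.
\item[(b)] The modules $\cE(G,F)$, $\cE(F,F)$ and $\cE(F,G)$ have the same support $\cV(F)$ in $\Proj A$. It is a closed $\mathbb{G}_m$-stable subset of $X_d$, and $\supp(F)=\cV(F)\cap Z_d$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) No point of $Z_d$ contains all the $a_\lambda$. By Proposition~\ref{prop:support},
\[ \bigodot_{\lambda\vdash d}\Kos(a_\lambda)=0. \]
So it suffices to show that $\cE(F,F')$ is finitely generated whenever $\cE(F,F'\odot\Kos(a_\lambda))$ is. In that case $\cE(F,F')/a_\lambda\cE(F,F')$ is finitely generated, by \eqref{eq:koszul} and because $A$ is Noetherian. Since $a_\lambda$ has positive degree, lifts of homogeneous generators of this quotient generate $\cE(F,F')$.

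(b) The three modules are finitely generated and have bihomogeneous annihilators. Their supports are thus the closures of the bihomogeneous points they contain. It remains to show, for any bihomogeneous $z\in\Proj A$, that each module vanishes at $z$ if and only if $z\notin\supp(F)$.

Suppose that one of the modules vanishes at $z$. Since $F$ lies in the thick subcategory generated by $G$, we have $\cE(F,F)_z=0$. So some bihomogeneous $a\notin z$ annihilates the identity of $F$. Then $F\odot\cL^e$ is a summand of $F\odot\Kos(a)$, where $e$ is the first degree of $a$. By Proposition~\ref{prop:support}(b), $z\notin\supp(F)$.

Conversely, suppose that $z\notin\supp(F)$. Let $b_1,\dots,b_n$ be bihomogeneous generators of $z$, and put $F_i=F\odot\Kos(b_1)\odot\dots\odot\Kos(b_i)$. Every point of $\supp(F_n)$ strictly contains $z$. By Theorem~\ref{thm:localizing}, $F_n$ lies in the localizing subcategory generated by the compact objects $G\odot\Kos(a)$ with $a\notin z$ bihomogeneous. As $F_n$ is compact, it lies in the thick subcategory they generate \cite[Lemma 2.2]{Ne2}. For any compact $F'$, the module $\cE(F',G\odot\Kos(a))$ is killed by $a^2$, by \eqref{eq:koszul}. Hence $\cE(F',F_n)_z=0$.

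If $\cE(F',F_i)_z=0$, then \eqref{eq:koszul} shows that $\cE(F',F_{i-1})/b_i\cE(F',F_{i-1})$ vanishes at $z$. Here the omitted low degrees do not matter, because $z\in\Proj A$. By (a) and Nakayama's lemma, $\cE(F',F_{i-1})_z=0$. Descending to $i=0$, we obtain $\cE(F',F)_z=0$ for all compact $F'$. This covers the first two modules. The dual $F^\vee$ is a summand of $F^\vee\odot F\odot F^\vee$, so $z\notin\supp(F^\vee)$. Therefore $\cE(F,G)_z\cong\cE(G^\vee,F^\vee)_z=0$ as well.
\end{proof}

We call $\cV(F)$ the \emph{support variety} of $F$.

\subsection{\bf Thick ideals} We can now determine the Balmer spectrum.

\begin{theorem} \label{thm:thick}
Let $k$ be a commutative Noetherian ring and let $d\geq1$.
\begin{itemize}
\item[(a)] The assignment $Y\mapsto\{F\in\cT_d^c:\supp(F)\subseteq Y\}$ is a bijection from the specialization closed subsets of $Z_d$ to the thick ideals of $\cT_d^c$.
\item[(b)] The map $z\mapsto\{F\in\cT_d^c:z\notin\supp(F)\}$ is a homeomorphism $Z_d\to\Spc(\cT_d^c)$.
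\item[(c)] The category $\cT_d$ is stratified in the sense of \cite{BHS}, and every smashing ideal of $\cT_d$ is generated by compact objects.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The support of a compact object is closed, by Theorem~\ref{thm:fg}(b). Every closed subset is the support of a product of objects $\Kos(a)$, so the map is injective. A thick ideal consists of the compact objects in the localizing ideal that it generates \cite[Lemma 2.2]{Ne2}. Surjectivity thus follows from Theorem~\ref{thm:localizing}.

(b) By (a) and Proposition~\ref{prop:support}(d), the pair $(Z_d,\supp)$ is a classifying support datum. Any such datum is isomorphic to the spectrum \cite[Theorem 5.2]{Ba}.

(c) For $Y$ specialization closed, let $e_Y\to\one\to f_Y$ be the idempotent triangle of the corresponding thick ideal. The object $e_Y$ is built from that ideal, and $f_Y$ annihilates it. Hence $\supp(e_Y)\subseteq Y$ and $\supp(f_Y)\cap Y=\varnothing$. The two supports cover $Z_d$, so they are $Y$ and its complement. If $\{z\}=Y\setminus Y'$, it follows that $e_Y\odot f_{Y'}$ has support $\{z\}$. By Theorem~\ref{thm:localizing} it generates a minimal localizing ideal. When the spectrum is Noetherian, this minimality implies stratification, and stratification implies the assertion on smashing ideals \cite[Theorems 3.22, 4.1 and 9.11]{BHS}.
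\end{proof}

\begin{remark}
Let $k$ be a field of characteristic $p$. The stratum $\rho=(1^d)$ is the chart $a_{(1^d)}\neq0$ of $X_d$. By \eqref{eq:test}, the part of $\cV(F)$ in this chart corresponds to the usual support variety of the image of $F$ under the Schur functor.

If $d=pw+s$ with $0\leq s<p$ and $w<p$, then $X_d$ consists of the polynomials $x_1^sg(x_1^p,x_p)$, where $g$ is a binary form of degree $w$. Thus $X_d\cong\mathbb{P}^w$. For $p=2$ and $d=4$, the variety $X_4$ is the union of the two projective planes spanned by $\{x_1^4,x_1^2x_2,x_2^2\}$ and by $\{x_1^4,x_2^2,x_4\}$.
\end{remark}

\section{Rates of Growth}

\subsection{} From now on, $k$ is a field of characteristic $p>0$. Every object of $\cT_d^c$ has a finite projective resolution, so complexity in the usual sense is zero. The quantity measured by support varieties is instead the growth under Koszul duality. For $F\in\cT_d^c$, put $|F|:=\sum_i\dim\HH^i(F)(k^d)$.

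\begin{theorem} \label{thm:growth}
Let $F\in\cT_d^c$ be nonzero.
\begin{itemize}
\item[(a)] For integers $n$ of fixed sign and parity and of sufficiently large absolute value, $|\Theta^nF|$ is a polynomial in $n$ of degree $\dim\cV(F)$.
\item[(b)] One has $\dim\cV(F)\leq\dim\cV(\Gamma^d)=\lfloor d/p\rfloor$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Since $\Lambda^d$ is invertible, $\cV(\Theta F)=\cV(F)$, so we may assume that $n$ is even. Take $G=(k^d)^{\otimes d}$, so that $|F|=\dim\Hom^\bullet(G,F)$. By Lemma~\ref{lem:sphere}(a) and Serre duality, for $m\geq0$ we have
\[ |\Theta^{-2m}F|=\dim\cE(G,F)_m\quad\text{and}\quad|\Theta^{2m+2}F|=\dim\cE(F,G)_m. \]
The ring $A$ is generated in degree one. By Theorem~\ref{thm:fg}, both sequences are eventually given by Hilbert polynomials of degree $\dim\cV(F)$.

(b) We have $\cV(\Gamma^d)=X_d$. The morphisms \eqref{eq:mult} have finite fibres, by unique factorization. So $\dim X_d$ is the largest value of $\sum s_i$ subject to $\sum p^{s_i}=d$. Since $ps\leq p^s$, this is at most $\lfloor d/p\rfloor$, and the bound is attained when all $s_i\leq1$ and as many as possible equal $1$.
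\end{proof}

\section{Tensor Products, Twists, and Young Modules}

\subsection{} For closed subsets $Y\subseteq X_a$ and $Y'\subseteq X_b$, let $Y\cdot Y'\subseteq X_{a+b}$ be the image of $Y\times Y'$ under multiplication of polynomials. Let $Y^{(1)}\subseteq X_{pa}$ be the image of $Y$ under the substitution $x_n\mapsto x_{pn}$, and define $Y^{(i)}$ by iteration.

\begin{theorem} \label{thm:products}
Let $F\in\cT_a^c$ and $F'\in\cT_b^c$. Then
\begin{itemize}
\item[(a)] $\cV(F\otimes F')=\cV(F)\cdot\cV(F')$;
\item[(b)] $\cV(F^{(1)})=\cV(F)^{(1)}$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose $n$ large, and use the generator $G_d=(k^n)^{\otimes d}$ in each degree $d$ that occurs.

(a) Restriction from $\Sigma_{a+b}$ to $\Sigma_a\times\Sigma_b$ is a tensor functor, and its right adjoint sends $F\boxtimes F'$ to $F\otimes F'$. The restriction of $G_{a+b}$ is $G_a\boxtimes G_b$. The shuffle map identifies $\cL_a\boxtimes\cL_b$ with the restriction of $\cL_{a+b}$, and it sends $z_\pi\otimes z_{\pi'}$ to $z_{\pi\sqcup\pi'}$. By adjunction and the K\"unneth formula,
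\begin{equation} \label{eq:segre}
\cE(G_{a+b},F\otimes F')_m\cong\cE(G_a,F)_m\otimes_k\cE(G_b,F')_m.
\end{equation}

Call a set partition \emph{mixed} if one of its blocks meets both $\{1,\dots,a\}$ and its complement. If $\pi$ is mixed, then $\C^\pi$ does not contain the vector $u=(1^a,0^b)$, which is fixed by $\Sigma_a\times\Sigma_b$. Translation by $tu$, for $t\in[0,\infty]$, is thus an equivariant null homotopy of the inclusion of the union of the mixed diagonals in $\Sph^{\wedge(a+b)}$. By equivariant cellular approximation, the inclusion is equivariantly null homotopic on chains. Hence the mixed partitions contribute zero to the restriction of $\alpha_\lambda$, and
\[ \sum_{\lambda\vdash a+b}\res(\alpha_\lambda)\,x_\lambda=\sum_{\mu\vdash a,\ \nu\vdash b}(\alpha_\mu\boxtimes\alpha_\nu)\,x_\mu x_\nu. \]

So $A_{a+b}$ acts on \eqref{eq:segre} through the multiplication morphism $\Proj A_a\times\Proj A_b\to\Proj A_{a+b}$. The sheaf defined by the left side of \eqref{eq:segre} is therefore the direct image of the external tensor product of the sheaves defined by the two factors. The morphism is finite, and (a) follows by taking supports.

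(b) Take $\rho=(p^a)$, so that $\Br_\rho$ is a tensor functor $\cT_{pa}\to\cT_a$. By \eqref{eq:twist}, its right adjoint is the Frobenius twist. It sends $G_{pa}$ to $G_a$ and $\cL_{pa}$ to $\cL_a$. By Section~\ref{S:restriction}, it sends $\alpha_{p\mu}$ to $\alpha_\mu$ and the other diagonal classes to zero. Thus $\cE(G_{pa},F^{(1)})\cong\cE(G_a,F)$, where $A_{pa}$ acts through the closed embedding given by $x_n\mapsto x_{pn}$.
\end{proof}

\subsection{} Write $\lambda\vdash d$ as $\sum_ip^i\lambda(i)$, where each $\lambda(i)$ is $p$-restricted. Let $\rho(\lambda)$ be the partition with $|\lambda(i)|$ parts equal to $p^i$. Let $L(\lambda)$ be the simple functor of highest weight $\lambda$, and let $P(\lambda)$ be its projective cover. Under the equivalence of Section~\ref{S:young}, $P(\lambda)$ corresponds to the Young module $Y^\lambda$. We write $I$ for the identity functor, and we omit factors of degree zero from products. Part (b) below extends the computation of the variety of $Y^\lambda$ in \cite{HN} from the affine chart to all of $X_d$.

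\begin{cor}
Let $\lambda\vdash d$ and let $\rho=\rho(\lambda)$.
\begin{itemize}
\item[(a)] $\cV(\Gamma^\lambda)=\cV(\Lambda^\lambda)=\cV(S^\lambda)=X_{\lambda_1}\cdot X_{\lambda_2}\cdots$.
\item[(b)] $\cV(P(\lambda))=X_{\rho_1}\cdot X_{\rho_2}\cdots$.
\item[(c)] $\cV(L(\lambda))=\prod_i\cV(L(\lambda(i)))^{(i)}$.
\item[(d)] The minimal nonzero thick ideals of $\cT_d^c$ are those generated by the functors $I^{(s_1)}\otimes\dots\otimes I^{(s_m)}$, one for each $p$-adic partition $(p^{s_1},\dots,p^{s_m})$ of $d$.
\end{itemize}
\end{cor}

\begin{proof}
(a) The objects $\Gamma^n$, $\Lambda^n$ and $S^n$ are invertible, so each has variety $X_n$. Apply Theorem~\ref{thm:products}(a).

(b) By the theory of Young vertices (cf.\ \cite{Er}), $Y^\lambda$ is a summand of $M^\rho$, and its restriction to $\Sigma_\rho$ has a trivial summand. The second fact shows that $M^\rho$ is a summand of $Y^\lambda\otimes M^\rho$. So $P(\lambda)$ and $\Gamma^\rho$ generate the same ideal, and (a) applies.

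(c) This follows from Steinberg's theorem and Theorem~\ref{thm:products}.

(d) Let $\sigma=(p^{s_1},\dots,p^{s_m})$. The maximal homogeneous ideal of $H_{W_\sigma}$ is sent to the rational point $x_\sigma$. By Theorem~\ref{thm:points}(b), the points $x_\sigma$ are exactly the closed points of $Z_d$. By Theorem~\ref{thm:products}, the given functor has variety $\{x_\sigma\}$. Now apply Theorem~\ref{thm:thick}(a).
\end{proof}

We close with two questions. First, what are the varieties of the Weyl functors and of the $p$-restricted simple functors? We have not determined them, and an answer would contain the varieties of all Specht modules and all simple modules for $\Sigma_d$. Second, is there an analogue of $X_d$ for the $q$-Schur algebras, where no internal tensor product is available?

\end{document}
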